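\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BT}{\operatorname{BT}}
\newcommand{\Arc}{\operatorname{Arc}}
\newcommand{\Ab}{\operatorname{Ab}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tB}{\widetilde{B}}
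\newcommand{\dbar}{\bar\partial}

\title[Presentations for stabilized groups of branch curves]
{Presentations for stabilized groups of branch curves from symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find a presentation for the stabilized fundamental group of the branch curve complement of any generic covering of the projective plane of degree at least five, algebraic or not. It depends only on the degree and on the group of the ramification curve with its peripheral data. For approximately holomorphic coverings, this computes the invariants $G_k$ of Auroux, Donaldson, Katzarkov and Yotov for every closed integral symplectic 4-manifold. In particular, we prove their conjecture on these invariants for all simply connected symplectic 4-manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%=========================================================
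\section{Introduction}
%=========================================================
The fundamental group of the complement of a branch curve has been studied since Zariski, and Moishezon and Teicher proposed it as an invariant of algebraic surfaces, cf. \cite{M1,M2,T}. We study its symplectic counterpart, which turns out to be a four-dimensional relative of the braid twist group of a decorated surface.

\subsection{Motivation}\label{sec:mot}
Let $(X,\omega)$ be a closed connected symplectic 4-manifold with a line bundle $L$ such that $c_1(L)=[\omega]/2\pi$. By Auroux and Katzarkov \cite{A2,AK}, for $k\gg0$ three approximately holomorphic sections of $L^{\otimes k}$ define a branched covering $f_k\colon X\to\CP^2$ of degree $n=n_k=k^2c_1(L)^2$. Its branch curve $D_k$ is canonical up to isotopy and up to creation and cancellation of pairs of nodes. These moves can change $\pi_1(\CC^2-D_k)$.

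Auroux, Donaldson, Katzarkov and Yotov \cite{ADKY} therefore introduced a quotient $G_k$ of $\pi_1(\CC^2-D_k)$, the \emph{stabilized group} (see Definition~\ref{def:stab}). It is a symplectic invariant of $X$ and fits into an exact sequence
\[1\to G_k^0\to G_k\to S_n\times\ZZ\to\ZZ_2\to1.\]
Put $L_k=kc_1(L)$, let $K_X$ be the canonical class, and let
\[\Lambda_k=\{(\alpha\cdot L_k,\ \alpha\cdot(K_X+3L_k))\mid\alpha\in H_2(X;\ZZ)\}\subset\ZZ^2.\]
For simply connected $X$ they constructed a surjection $\phi_k\colon\Ab G_k^0\to(\ZZ^2/\Lambda_k)^{n-1}$ \cite[Theorem~1.5]{ADKY}, and they made the following conjecture.

\medskip
\noindent\textbf{Conjecture} (\cite[Conjecture~1.6]{ADKY}). \emph{If the symplectic manifold $X$ is simply connected and $k\gg0$, then $\Ab G_k^0\cong(\ZZ^2/\Lambda_k)^{n-1}$ and $[G_k^0,G_k^0]$ is a quotient of $(\ZZ_2)^2$.}
\medskip

We prove this conjecture, and we determine $G_k$ with no assumption on $\pi_1(X)$. Let $T_k\to X$ be the fibre product of the circle bundles with Euler classes $L_k$ and $K_X+3L_k$. Let $z\in\pi_1(T_k)$ be the class of the second circle. Then, for $k\gg0$, the group $G_k$ has the following presentation.
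\begin{itemize}
\item Generators: $x_{ij}(g)$, for $1\le i\ne j\le n$ and $g\in\pi_1(T_k)$.
\item Relations: for distinct indices $i,j,l,m$,
\begin{align}
&x_{ij}(g)=x_{ji}(g^{-1}z),\label{R1}\\
&[x_{ij}(g),x_{lm}(h)]=1,\label{R2}\\
&x_{ij}(g)\,x_{jl}(h)\,x_{ij}(g)^{-1}=x_{il}(gh).\label{R3}
\end{align}
\end{itemize}
Thus $G_k$ depends only on the oriented homotopy type of $X$ together with the classes $c_1(L)$ and $K_X$.

\subsection{Braid twist groups via wreath products}
Our terminology and the form of our presentation follow the work of Qiu and Zhou \cite{QZ} on the braid twist group, the subgroup of a surface braid group generated by the half twists along arcs. They show that this group is presented by the conjugation relations between arcs \cite[\S5]{QZ}. To prove that a list of relations is sufficient, they construct an action of the point-pushing generators of the ambient braid group on the abstractly presented group \cite[\S4]{QZ}. The action is checked one relation at a time, and the hardest case is settled by moving arcs out of the way to a spare fifth point \cite[Appendix~A]{QZ}.

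Our argument in dimension four resembles this scheme, though we do not use the theorems of \cite{QZ}. The decorating points are replaced by a fibre of the covering $f\colon X\to\CP^2$. The decorated surface is replaced by the complement of the ramification curve $R$ in the affine part of $X$, with fundamental group $\Pi$. The ambient braid group is then the wreath product $\Pi\wr S_n$. A geometric generator lifts to an arc which joins two points of the fibre through a point of $R$, and we show that in the stabilized group it is determined by this arc. The key step, Lemma~\ref{lem:key}, constructs an action which moves one end of an arc while the other end stays fixed. It is checked on the conjugation relations with the help of a spare fifth sheet.

No complex structure or positivity enters this argument, so it applies to every generic covering of degree at least five. Symplectic geometry is needed only afterwards, to compute $\Pi$ and the peripheral subgroup of $R$ by Donaldson's Morse-theoretic argument \cite{D}.

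\subsection{Relation with earlier computations}
The published verifications of the conjecture that we know of all concern projective surfaces, and they rest on degenerations and explicit braid monodromy. They include $\CP^2$ and $\CP^1\times\CP^1$ (Moishezon), complete intersections (Robb), the Hirzebruch surface $\mathbb{F}_1$ and double covers of $\CP^1\times\CP^1$; see \cite[\S4]{ADKY} and also \cite{FT}. The groups found there are built from Moishezon's quotient $\tB_n$ of the braid group \cite{M2}, which is the case $\Pi=\ZZ$, $z=1$ of our presentation. The exact commutator subgroup in Theorem~\ref{thm:sc} is the one suggested by the examples of \cite[\S4]{ADKY}. Shimada \cite{Sh} related the projective case to Grassmannian dual varieties.

The closest general result is due to Liedtke \cite{L}, and uses the Coxeter covers of Rowen, Teicher and Vishne \cite{RTV}. For a projective surface, he computes the further quotient in which the geometric generators are involutions and those with overlapping transpositions satisfy the braid relation. The answer is a central extension of a subgroup of a wreath product. That quotient loses the class $z$, and with it the canonical class. We impose neither of the two extra families of relations.

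The description of meridians by paths modulo a peripheral subgroup is the fundamental quandle of knot theory \cite{J,FR}, and the map to $\Pi\wr S_n$ is the classical one of Kaloujnine and Krasner.

\subsection{Context and notations}
Section~\ref{sec:pre} recalls generic coverings and their groups. Section~\ref{sec:bt} introduces the braid twist group of a triple $(\Pi,P,z)$. Section~\ref{sec:main} identifies the stabilized group with such a group, and Section~\ref{sec:symp} treats symplectic manifolds. Commutator calculations are collected in Appendix~\ref{app}. The main results are
\begin{description}
\item[Theorem~\ref{thm:pre}] A presentation for the stabilized group of any generic covering of degree at least five.
\item[Theorem~\ref{thm:symp}] A presentation for $G_k$, for every closed integral symplectic 4-manifold.
\item[Theorem~\ref{thm:sc}] The conjecture above, with the exact commutator subgroup.
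\item[Corollary~\ref{cor:inv}] Homotopy invariance of $G_k$.
\end{description}

We use the following conventions.
\begin{itemize}
\item \textbf{Multiplication:} groups act on the left, and in a product $ab$ of loops, $b$ is traversed first. We write $[a,b]=aba^{-1}b^{-1}$.
\item \textbf{Support:} if an element is sent to a transposition $(i\,j)\in S_n$, its \emph{support} is $\{i,j\}$. Two such elements are \emph{disjoint} if their supports are.
\item \textbf{Lattice:} $\RR_n\cong\ZZ^{n-1}$ is the group of vectors in $\ZZ^n$ with sum zero.
\end{itemize}

%=========================================================
\section{Preliminaries}\label{sec:pre}
%=========================================================

\subsection{Generic coverings and stabilized groups}
Let $\pi\colon\CP^2-\{pt\}\to\CP^1$ be a linear projection. A curve $D\subset\CP^2-\{pt\}$ is \emph{braided} \cite[Definition~3.3]{A3} if it satisfies the following conditions. Its only singularities are complex cusps and transverse double points of either sign. Elsewhere it is positively transverse to the fibres of $\pi$, except at finitely many nondegenerate tangencies. All these special points lie in different fibres.

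\begin{definition}[Generic coverings]
Let $X$ be a closed connected oriented 4-manifold. A smooth map $f\colon X\to\CP^2$ is a \emph{generic covering} if
\begin{enumerate}
\item near each point it is given, in orientation-preserving coordinates, by $(x,y)\mapsto(x,y)$, $(x^2,y)$ or $(x^3-xy,y)$;
\item its critical set $R$, the \emph{ramification curve}, is connected;
\item $D=f(R)$ is a braided curve, and $f|_R$ is injective outside a finite set.
\end{enumerate}
\end{definition}

Let $n$ be the degree of $f$. Fix a line $\ell$ which is the closure of a fibre of $\pi$ without special points, and put
\[\CC^2=\CP^2-\ell,\qquad H=f^{-1}(\ell),\qquad\tG=\pi_1(\CC^2-D).\]
The surface $H$ is smooth and transverse to $R$. Let $\theta\colon\tG\to S_n$ be the monodromy of $f$ and $\varepsilon\colon\tG\to\ZZ$ the linking number with $D$.

Let $D'$ be the smooth part of $D\cap\CC^2$. A \emph{tether} is a path in $\CC^2$ from the base point to $D'$ which meets $D$ only at its end, and there transversally. Let $Q$ be the set of tethers up to homotopy through tethers. Following $q\in Q$, circling $D$ once positively and returning gives an element $\partial q\in\tG$, called a \emph{geometric generator}. The permutation $\theta(\partial q)$ is a transposition. Since $X$ is connected, $\theta$ is onto.

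The group $\tG$ acts on $Q$ by changing the initial part of a path, and $\partial(g\cdot q)=g(\partial q)g^{-1}$. The action is transitive because $D'$ is connected. The stabilizer $\Per(q)$ of $q$ is the image of the fundamental group of the normal circle bundle of $D'$. It contains $\partial q$ in its centre.

Take a standard system of tethers $q_1,\dots,q_d$ in a generic fibre of $\pi$, where $d=\deg D$, and put $\gamma_i=\partial q_i$. Dragging $q_i$ along a loop in the base of $\pi$ turns it into a tether $w\cdot q_j$ in the same fibre. Here $j$ and the word $w$ in $\gamma_1,\dots,\gamma_d$ are given by the braid monodromy. The dragging is a homotopy of tethers, so
\begin{equation}\label{eq:drag}
q_i=w\cdot q_j\quad\text{in }Q.
\end{equation}

\begin{proposition}[Zariski--van Kampen, cf. {\cite[\S2]{ADKY}}]\label{prop:zvk}
The group $\tG$ is presented by the generators $\gamma_1,\dots,\gamma_d$ and the relations $\gamma_i=w\gamma_jw^{-1}$ arising as in \eqref{eq:drag}. The positive meridian $\delta$ of $\ell$ is central in $\tG$, and $\pi_1(\CP^2-D)=\tG/\langle\delta\rangle$.
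\end{proposition}

\begin{definition}[{\cite[Definitions~2.2 and 2.4]{ADKY}}]\label{def:stab}
Let $C\subset\tG$ be the normal subgroup generated by the commutators of disjoint geometric generators. The \emph{stabilized group} of $f$ is $G(f)=\tG/C$. Its \emph{reduced subgroup} $G^0(f)$ is the kernel of $(\theta,\varepsilon)\colon G(f)\to S_n\times\ZZ$. The projective stabilized group is $G(f)/\langle\delta\rangle$.
\end{definition}

\subsection{The triple of the ramification curve}\label{sec:triple}
A \emph{triple} $(\Pi,P,z)$ consists of a group $\Pi$, a subgroup $P$, and an element $z$ of the centre of $P$.

\begin{definition}
The \emph{triple of $f$} is given by $\Pi=\pi_1(X-(R\cup H))$, the image $P\subset\Pi$ of the fundamental group of the normal circle bundle of $R-H$, and the class $z$ of the positively oriented fibre of this bundle.
\end{definition}

The group $\Pi$ is a quotient of $\pi_1(X-f^{-1}(D\cup\ell))\subset\tG$, and every meridian of $H$ is a lift of a conjugate of $\delta$. By Proposition~\ref{prop:zvk}, all these meridians define one central element of $\Pi$, again denoted by $\delta$. Looking near a point of $R\cap H$ we see that $\delta\in P$. So we have
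\begin{equation}\label{eq:delta}
\delta\in P,\qquad\Pi/\langle\delta\rangle=\pi_1(X-R).
\end{equation}

\subsection{Quasiholomorphic coverings}
Let $(X,\omega)$ and $L$ be as in Section~\ref{sec:mot}. Choose a compatible almost complex structure, with metric $g$, and a unitary connection on $L$ of curvature $-i\omega$. All norms are taken in the metric $kg$, and all constants are independent of $k$.

Sections $s_k$ are \emph{asymptotically holomorphic} if $|\nabla^js_k|=O(1)$ and $|\nabla^j\dbar s_k|=O(k^{-1/2})$ for each $j\geq0$. Sections of line bundles are \emph{uniformly transverse} if there is $\eta>0$ such that $\nabla s_k$ has a right inverse of norm at most $\eta^{-1}$ wherever $|s_k|\le\eta$. We need the following properties of the coverings of \cite{A2,AK}.

\begin{theorem}[{\cite{A2,AK}; see \cite[Definition~3.2 and Theorem~3.1]{A3}}]\label{thm:AK}
For $k\gg0$ the map $f_k=(s_k^0:s_k^1:s_k^2)$ is a generic covering, with local models in approximately holomorphic coordinates. Moreover:
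\begin{enumerate}
\item the sections $s_k$ of $\CC^3\otimes L^{\otimes k}$ are asymptotically holomorphic, and $|s_k|$ is bounded below by a positive constant;
\item the Jacobian $\Jac(f_k)=\bigwedge^2\partial f_k$ is uniformly transverse, and its zero set is the ramification curve.
\end{enumerate}
Here $\partial$ and $\dbar$ refer to an almost complex structure $J=J_k$ whose difference from the chosen one is $O(k^{-1/2})$ in every $C^j$ norm.
\end{theorem}

By definition, $G_k=G(f_k)$ and $G_k^0=G^0(f_k)$.

%=========================================================
\section{The braid twist group of a triple}\label{sec:bt}
%=========================================================
Fix a triple $(\Pi,P,z)$ and $n\ge5$. Let $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_n$ be a free right $\Pi$-set with $n$ orbits, which we call \emph{fibres}. Its group of $\Pi$-equivariant permutations is the wreath product $W=\Pi\wr S_n$.

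An \emph{arc} is a pair $(u,u')$ of points of $\Omega$ in different fibres, taken modulo
\begin{equation}\label{eq:arc}
(u,u')\sim(up,u'p)\quad(p\in P),\qquad(u,u')\sim(u',uz).
\end{equation}
So the class of $(u,u')$ consists of the pairs $(up,u'p)$ and $(u'p,uzp)$ with $p\in P$. The group $W$ acts diagonally on the set $\Arc$ of arcs. The \emph{half twist} along $a=(u,u')$ is the element $\mu(a)\in W$ which sends $u$ to $u'$, sends $u'$ to $uz$, and is the identity on the other $n-2$ fibres. It respects \eqref{eq:arc} because $z$ is central in $P$.

\begin{definition}[Braid twist groups]\label{def:bt}
The group $\BT_n(\Pi,P,z)$ is given by the following presentation.
\begin{itemize}
\item Generators: $x_a$, $a\in\Arc$.
\item Relations: $x_ax_bx_a^{-1}=x_{\mu(a)\cdot b}$, for all $a,b\in\Arc$.
\end{itemize}
When $P=\Pi$ we write $\BT_n(\Pi,z)$.
\end{definition}

There are homomorphisms $\psi\colon x_a\mapsto\mu(a)$ to $W$ and $\varepsilon\colon x_a\mapsto1$ to $\ZZ$. Let $\theta$ be the composition of $\psi$ with $W\to S_n$. The \emph{reduced subgroup} is the kernel of $(\theta,\varepsilon)$. The relations give
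\begin{equation}\label{eq:conj}
gx_ag^{-1}=x_{\psi(g)\cdot a}\quad\text{for all }g\in\BT_n(\Pi,P,z).
\end{equation}
In particular, $\ker\psi$ is central.

\begin{proposition}\label{prop:alt}
The group $\BT_n(\Pi,z)$ is presented by the generators $x_{ij}(g)$, for $i\ne j$ and $g\in\Pi$, and the relations \eqref{R1}--\eqref{R3}.
\end{proposition}

\begin{proof}
Write $\Omega_i=\Pi\times\{i\}$. An arc between $\Omega_j$ and $\Omega_i$ has exactly one representative of the form $((1,j),(g,i))$, and we let $x_{ij}(g)$ be the corresponding generator. Exchanging $i$ and $j$ by \eqref{eq:arc} gives \eqref{R1}. The half twist along this arc is the monomial matrix with entry $g$ at $(i,j)$ and entry $g^{-1}z$ at $(j,i)$. So the relations of Definition~\ref{def:bt} are \eqref{R2}, \eqref{R3} and
\begin{equation}\label{R4}
x_{ij}(g)\,x_{ij}(h)\,x_{ij}(g)^{-1}=x_{ij}(gh^{-1}g).
\end{equation}

The last relation follows from the others. Indeed, $x_{ij}(h)=x_{il}(h)x_{lj}(1)x_{il}(h)^{-1}$. By \eqref{R1} and \eqref{R3}, conjugation by $x_{ij}(g)$ sends $x_{il}(h)$ to $x_{jl}(g^{-1}zh)$ and $x_{lj}(1)$ to $x_{li}(g^{-1})$. Hence it sends $x_{ij}(h)$ to $x_{ji}(g^{-1}zhg^{-1})=x_{ij}(gh^{-1}g)$.
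\end{proof}

The next two propositions are proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:ab}
Let $G^0$ be the reduced subgroup of $\BT_n(\Pi,z)$. Then
\[\psi(G^0)=\{(g_1,\dots,g_n)\in\Pi^n\mid g_1\cdots g_n\in[\Pi,\Pi]\},\]
and $\psi$ induces an isomorphism $\Ab G^0\cong\Ab\Pi\otimes\RR_n$.
\end{proposition}

\begin{proposition}\label{prop:comm}
Suppose in addition that $\Pi$ is abelian and is generated by $z$ and one other element. Then $[G^0,G^0]\cong(\ZZ_2)^r$, where $r$ is the number of homomorphisms $\chi\colon\Pi\to\ZZ_2$ with $\chi(z)=1$. If $r>0$, there is an isomorphism $\Pi/2\Pi\cong[G^0,G^0]$ which is natural in $(\Pi,z)$.
\end{proposition}

%=========================================================
\section{A presentation for the stabilized group}\label{sec:main}
%=========================================================

\begin{theorem}\label{thm:pre}
Let $f\colon X\to\CP^2$ be a generic covering of degree $n\ge5$, with triple $(\Pi,P,z)$. Then there is an isomorphism
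\[G(f)\cong\BT_n(\Pi,P,z).\]
It maps the set of geometric generators onto the set of generators $x_a$, and it is compatible with $\theta$ and $\varepsilon$.
\end{theorem}

\begin{corollary}\label{cor:solv}
The group $G(f)$ is a central extension of a subgroup of $\Pi\wr S_n$. It is virtually solvable if and only if $\pi_1(X-R)$ is.
\end{corollary}

\begin{proof}
The first claim follows from \eqref{eq:conj}. A subgroup of index $n$ in $G(f)$ surjects onto $\Pi$ (see Lemma~\ref{lem:geo}), and $\Pi$ is a central extension of $\pi_1(X-R)$ by \eqref{eq:delta}. This gives the second claim.
\end{proof}

We now prove Theorem~\ref{thm:pre}, starting by isolating the properties of $G(f)$ that will be used.

\begin{definition}
An \emph{$n$-sheeted system} consists of a group $G$, a transitive $G$-set $M$, a map $\partial\colon M\to G$ and a surjection $\theta\colon G\to S_n$, such that
\begin{itemize}
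\item[(S1)] $\partial(g\cdot a)=g(\partial a)g^{-1}$ and $\partial a\cdot a=a$;
\item[(S2)] $G$ is presented by the generators $\partial a$, $a\in M$, and the relations $(\partial a)(\partial b)(\partial a)^{-1}=\partial(\partial a\cdot b)$;
\item[(S3)] each $\theta(\partial a)$ is a transposition;
\item[(S4)] $\partial a\cdot b=b$ whenever $a$ and $b$ are disjoint.
\end{itemize}
\end{definition}

For such a system, let $M_{ij}=M_{ji}$ be the set of elements with support $\{i,j\}$. Let $G_i\subset G$ be the stabilizer of $i$, and let $N_i$ be the subgroup generated by the $\partial a$ whose support does not contain $i$. Then $N_i$ is normal in $G_i$. Fix $q\in M_{12}$. The \emph{triple of the system} is
\[\Pi=G_1/N_1,\qquad P=\text{the image of }\Stab(q)\cap G_1,\qquad z=(\partial q)^2N_1.\]
By (S1), $z$ lies in the centre of $P$.

\begin{lemma}\label{lem:geo}
The group $G=G(f)$ is part of an $n$-sheeted system whose triple is the triple of $f$. The image of $\partial$ is the set of geometric generators.
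\end{lemma}

\begin{proof}
Choose a tether $q$ with support $\{1,2\}$. Let $N_{12}\subset G$ be generated by the geometric generators disjoint from $\partial q$, and let $Z\subset G$ be generated by $N_{12}$ and the image of $\Per(q)$. Then $Z$ contains $\partial q$ and centralizes it. Put $M=G/Z$ and $\partial(gZ)=g(\partial q)g^{-1}$. There is an equivariant surjection $Q\to M$ compatible with $\partial$. Conditions (S1), (S3) and (S4) hold by construction.

To check (S2), let $\widehat G$ be the group presented there, with generators $\widehat a$. The assignment $\gamma_i\mapsto\widehat{q_i}$ sends a word $w\gamma_jw^{-1}$ to $\widehat{w\cdot q_j}$. By \eqref{eq:drag} and Proposition~\ref{prop:zvk}, it defines a homomorphism $\tG\to\widehat G$ with $\partial q'\mapsto\widehat{q'}$ for every tether $q'$. This homomorphism is onto, and it kills $C$ by (S4). The induced map $G\to\widehat G$ is inverse to the canonical map $\widehat G\to G$.

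It remains to identify the triple. The stabilizer $\tG_1\subset\tG$ of the first sheet is $\pi_1(X-f^{-1}(D\cup\ell))$. Write $f^{-1}(D)=R\cup E$, where $E$ is the closure of the unramified part. The meridians of $E$ are exactly the lifts of the geometric generators which fix the first sheet. Let $\widetilde N_1$ be the subgroup they generate. By general position,
\[\tG_1/\widetilde N_1=\pi_1(X-(R\cup H)).\]
If $a$ and $b$ are disjoint geometric generators, then one of them, say $b$, fixes the first sheet, and so does $aba^{-1}$. Hence $[a,b]\in\widetilde N_1$. This shows that $C\subset\widetilde N_1$, so $G_1/N_1=\pi_1(X-(R\cup H))$.

The group $\Per(q)$ preserves $\{1,2\}$ and so normalizes $N_{12}$, which lies in $N_1$. Therefore $Z\cap G_1$ and $\Per(q)\cap\tG_1$ have the same image in $G_1/N_1$. Consider the preimage under $f$ of the normal circle bundle of $D'$. The component reached by lifting $q$ to the first sheet is the normal circle bundle of $R\cap f^{-1}(D')$, and the image of its fundamental group is $\Per(q)\cap\tG_1$. Since $R\cap f^{-1}(D')$ is the complement of a finite set in $R-H$, the image in $G_1/N_1$ is the peripheral subgroup of $R-H$. Finally, $(\partial q)^2$ lifts to a meridian of $R$.
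\end{proof}

In the next two lemmas we consider an arbitrary $n$-sheeted system with $n\ge5$.

\begin{lemma}\label{lem:key}
The group $N_1\cap N_2$ acts trivially on $M_{12}$.
\end{lemma}

\begin{proof}
We construct an action of $G$ which moves only one end of an element of $M$.

\emph{Step 1: moving the fixed end.} Choose $a_i\in M_{1i}$ for $2\le i\le n$. Define elements of $G$ by $t_{ii}=1$ for all $i$, and
\[t_{i1}=\partial a_i,\qquad t_{1i}=(\partial a_i)^{-1},\qquad t_{ij}=(\partial a_j)(\partial a_i)(\partial a_j)^{-1}\]
for distinct $i,j\ne1$. Whenever $i\ne j$, the element $t_{ij}$ has the form $(\partial c)^{\pm1}$ with $c\in M_{ij}$. So it maps $M_{jl}$ bijectively onto $M_{il}$ for $l\notin\{i,j\}$. We claim that
\begin{equation}\label{eq:flat}
t_{ij}t_{jm}=t_{im}\quad\text{as maps }M_{ml}\to M_{il},\qquad l\notin\{i,j,m\}.
\end{equation}

First let $l\ne1$. It suffices to show that $t_{ij}=t_{i1}t_{1j}$ on $M_{jl}$. This is clear unless $1,i,j$ are distinct. In that case $t_{ij}=(\partial a_j)\,t_{i1}t_{1j}$, and $\partial a_j$ acts trivially on $M_{il}$ by (S4).

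Now let $l=1$. As $n\ge5$, there is an index $p\notin\{1,i,j,m\}$. The element $\partial a_p$ commutes with $t_{ij}$, $t_{jm}$ and $t_{im}$, and it maps $M_{m1}$ bijectively onto $M_{mp}$. So this case follows from the case $l=p$.

\emph{Step 2: the action.} For each $l$, let $Y_l$ be the quotient of $\bigsqcup_{i\ne l}M_{il}$ obtained by identifying $b\in M_{jl}$ with $t_{ij}\cdot b\in M_{il}$. Write $[b]_l$ for the class of $b$. By \eqref{eq:flat}, each of the maps $M_{il}\to Y_l$ is a bijection. Put $Y=Y_1\sqcup\dots\sqcup Y_n$. For $a\in M$ we define a permutation $\rho(a)$ of $Y$ by
\begin{equation}\label{eq:rho}
\rho(a)[b]_l=[\partial a\cdot b]_{\theta(\partial a)(l)},\qquad b\in M_{il},
\end{equation}
where $i\ne l$ is any index outside the support of $a$. This does not depend on $i$, because $\partial a$ commutes with $t_{ii'}$ when $i$ and $i'$ are both outside its support. By (S4), $\rho(a)$ is the identity on $Y_l$ when $l$ is outside the support of $a$.

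\emph{Step 3: the relations.} We check that $\rho(a)\rho(a')=\rho(\partial a\cdot a')\rho(a)$ for all $a,a'\in M$. If $a$ and $a'$ are disjoint, then $\partial a\cdot a'=a'$, and $\rho(a)$ and $\rho(a')$ move disjoint subsets of $Y$. Otherwise the supports of $a$, $a'$ and $\partial a\cdot a'$ lie in a set $I$ of at most three indices. To test the relation on $Y_l$, choose $i\notin I\cup\{l\}$ and use this $i$ in every application of \eqref{eq:rho}. The relation then becomes the corresponding relation in $G$. By (S2), $\rho$ extends to an action of $G$ on $Y$.

\emph{Step 4: conclusion.} Let $h\in N_1\cap N_2$ and $b\in M_{12}$. Write $h$ as a word in the generators of $N_1$ and apply \eqref{eq:rho} with $i=1$ to each letter. This gives $\rho(h)[b]_2=[h\cdot b]_2$. On the other hand, the generators of $N_2$ act trivially on $Y_2$, so $\rho(h)[b]_2=[b]_2$. Since $M_{12}\to Y_2$ is injective, $h\cdot b=b$.
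\end{proof}

Put $\Omega=G/N_1$. This is a free right $\Pi$-set with fibres $\Omega_i=\{gN_1\mid\theta(g)(1)=i\}$. Left multiplication gives a homomorphism $\psi\colon G\to\Pi\wr S_n$. If $i$ is outside the support of $a$ and $gN_1\in\Omega_i$, then $g^{-1}(\partial a)g\in N_1$. Hence
\begin{equation}\label{eq:triv}
\partial a\text{ acts trivially on }\Omega_i\text{ for every $i$ outside its support.}
\end{equation}

\begin{lemma}\label{lem:trans}
The group $G$ acts transitively on the ordered pairs of points of $\Omega$ lying in different fibres.
\end{lemma}

\begin{proof}
The action on $\Omega$ is transitive, and $N_1$ is the stabilizer of a point of $\Omega_1$. So it suffices to show that $N_1$ is transitive on $\Omega-\Omega_1$.

Join two points of $\Omega-\Omega_1$ by a sequence of steps, each of which applies some $(\partial a)^{\pm1}$. By \eqref{eq:triv} we may omit the steps which do not change the fibre. A step from $\Omega_i$ to $\Omega_j$ then has support $\{i,j\}$.

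Suppose that a step $e$ from $\Omega_i$ to $\Omega_1$ is followed by a step $e'$ from $\Omega_1$ to $\Omega_j$. Choose $p\notin\{1,i,j\}$ and $c\in\partial M_{1p}$. By \eqref{eq:triv}, $c$ acts trivially on $\Omega_i$ and $\Omega_j$. So we may replace $e$ and $e'$ by $cec^{-1}$ and $ce'c^{-1}$, whose supports are $\{i,p\}$ and $\{p,j\}$. After removing every visit to $\Omega_1$ in this way, all steps lie in $N_1$.
\end{proof}

\begin{proposition}\label{prop:sys}
For an $n$-sheeted system with $n\ge5$ and triple $(\Pi,P,z)$, there is a bijection $\Phi\colon M\to\Arc$ such that $\partial a\mapsto x_{\Phi(a)}$ defines an isomorphism $G\cong\BT_n(\Pi,P,z)$ compatible with $\theta$.
\end{proposition}

\begin{proof}
Put $\gamma=\partial q$, $u=N_1\in\Omega_1$ and $u'=\gamma N_1\in\Omega_2$. Then $\gamma u=u'$ and $\gamma u'=uz$. Together with \eqref{eq:triv}, this gives $\psi(\gamma)=\mu(u,u')$.

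The group $\Stab(q)$ preserves $\{1,2\}$, so it is the union of $\Stab(q)\cap G_1$ and $\gamma(\Stab(q)\cap G_1)$. An element $s\in\Stab(q)\cap G_1$ with image $p\in P$ commutes with $\gamma$, so $(su,su')=(up,u'p)$. Therefore the $\Stab(q)$-orbit of the pair $(u,u')$ is exactly its equivalence class under \eqref{eq:arc}. It follows that
\[\Phi(g\cdot q)=(gu,gu')\]
is a well-defined equivariant map $M\to\Arc$, and that $\psi(\partial a)=\mu(\Phi(a))$ for all $a$.

By Lemma~\ref{lem:trans}, $\Phi$ is onto. Suppose that $\Phi(g\cdot q)=\Phi(q)$. Then $(gu,gu')=(su,su')$ for some $s\in\Stab(q)$. The stabilizers of $u$ and $u'$ are $N_1$ and $\gamma N_1\gamma^{-1}=N_2$, so $s^{-1}g\in N_1\cap N_2$. By Lemma~\ref{lem:key}, $g\cdot q=s\cdot q=q$. Hence $\Phi$ is a bijection.

Since $\Phi(\partial a\cdot b)=\mu(\Phi(a))\cdot\Phi(b)$, it carries the presentation (S2) to that of Definition~\ref{def:bt}.
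\end{proof}

Theorem~\ref{thm:pre} now follows from Lemma~\ref{lem:geo} and Proposition~\ref{prop:sys}.

%=========================================================
\section{Presentations for the symplectic invariants}\label{sec:symp}
%=========================================================
In this section we compute the triple of $f_k$ and deduce the results announced in the introduction.

\subsection{The Lefschetz property}
We say that a generic covering is \emph{Lefschetz} if the fundamental group of the normal circle bundle of $R$ surjects onto $\pi_1(X-R)$. The proof of the next lemma is Donaldson's proof of the hyperplane theorem \cite{D} (cf. also \cite{A1}), applied to the Jacobian.

\begin{lemma}\label{lem:lef}
For $k\gg0$ the covering $f_k$ is Lefschetz, and its ramification curve is Poincar\'e dual to $K_X+3L_k$.
\end{lemma}

\begin{proof}
We drop the index $k$ from the sections. Consider the section
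\[\sigma=s^0\,\partial s^1\wedge\partial s^2+s^1\,\partial s^2\wedge\partial s^0+s^2\,\partial s^0\wedge\partial s^1\]
of $\bigwedge^{2,0}T^*X\otimes L^{\otimes3k}$. This bundle has curvature $-3ik\omega+O(k^{-1/2})$.

Where $s^0\ne0$ we have $\partial(s^1/s^0)\wedge\partial(s^2/s^0)=\sigma/(s^0)^3$. So $\sigma$ corresponds to $\Jac(f_k)$ under the canonical isomorphism $f_k^*\bigwedge^2T\CP^2\cong L^{\otimes3k}$. By Theorem~\ref{thm:AK}(1), this isomorphism and its inverse are bounded in $C^1$. Hence $\sigma$ vanishes exactly along $R$ and is uniformly transverse, with some constant $\eta$. By the local model, it winds once positively along the meridian $z$. This proves the second claim.

Next, $\sigma$ is asymptotically holomorphic. Indeed, for vectors $e_1,e_2$ of type $(1,0)$ we have $\sigma(e_1,e_2)=\det(s,\nabla_{e_1}s,\nabla_{e_2}s)$. For a vector $\bar e$ of type $(0,1)$, the difference $\nabla^2_{\bar e,e_i}s-\nabla^2_{e_i,\bar e}s$ is a scalar multiple of $s$, given by the curvature of $L^{\otimes k}$, up to $O(k^{-1/2})$. Such a multiple does not contribute to the determinant. All the remaining terms of $\dbar\sigma$, and their derivatives, are $O(k^{-1/2})$.

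On $X-R$ put $\varphi=\log|\sigma|^2$ and write $\nabla\sigma=\alpha\sigma$. Then $d\alpha$ is the curvature, $\alpha^{0,1}=\dbar\sigma/\sigma$, and
\begin{equation}\label{eq:alpha}
\operatorname{Re}\alpha=\tfrac12d\varphi,\qquad
\operatorname{Im}\alpha=-\tfrac12\,d\varphi\circ J+2\operatorname{Im}\alpha^{0,1}.
\end{equation}
At a critical point of $\varphi$, these formulas give $|\nabla\sigma|=O(|\dbar\sigma|)=O(k^{-1/2})$. For large $k$, uniform transversality then forces $|\sigma|\ge\eta$ at this point. Hence $\alpha^{0,1}$ and its first derivative are $O(k^{-1/2})$ there. Differentiating \eqref{eq:alpha}, we get $d(d\varphi\circ J)=6k\omega+O(k^{-1/2})$ at the critical point. Evaluating on $(v,Jv)$ gives
\[\Hess\varphi(v,v)+\Hess\varphi(Jv,Jv)=\bigl(-6+O(k^{-1/2})\bigr)|v|^2<0\qquad(v\ne0).\]

The critical set of $\varphi$ is compact, so this inequality still holds at the critical points of a Morse function obtained by a $C^2$-small compactly supported perturbation. Every real 3-plane in a tangent space contains a complex line. Hence every critical point has index at least two. For $c\gg0$, the set $\{\varphi\le-c\}$ is a tubular neighbourhood of $R$ with $R$ removed. Up to homotopy, $X-R$ is obtained from it by attaching cells of dimension at least two, which proves the first claim.
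\end{proof}

\begin{lemma}\label{lem:torus}
Let $f$ be a Lefschetz covering. Let $T\to X$ be the fibre product of the circle bundles whose Euler classes are dual to $H$ and $R$. Then $P=\Pi\cong\pi_1(T)$, with $\delta$ and $z$ corresponding to the two circles of the fibre.
\end{lemma}

\begin{proof}
Removing finitely many fibres from the normal circle bundle of $R$ gives a space whose fundamental group surjects onto that of the bundle. So $P$ surjects onto $\pi_1(X-R)$, and \eqref{eq:delta} gives $P=\Pi$. In particular $z$ is central. Thus the kernel of the surjection $\Pi\to\pi_1(X)$ is the central subgroup $\langle\delta,z\rangle$.

Sections with transverse zero sets $H$ and $R$ define a map $X-(R\cup H)\to T$ over $X$. It sends $\delta$ and $z$ to the two circles. By the homotopy exact sequence of $T\to X$, the kernel of $\pi_1(T)\to\pi_1(X)$ is
\[\ZZ^2/\{(\alpha\cdot H,\alpha\cdot R)\mid\alpha\in\pi_2(X)\}.\]
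Represent $\alpha$ by a sphere transverse to $H$ and $R$ and disjoint from $H\cap R$. Removing small discs around the intersection points shows that $\delta^{\alpha\cdot H}z^{\alpha\cdot R}=1$ in $\Pi$. So the map $\Pi\to\pi_1(T)$ is an isomorphism on the two kernels, and hence it is an isomorphism.
\end{proof}

\subsection{The main result}
Recall the torus bundle $T_k$ and the subgroup $\Lambda_k$ from Section~\ref{sec:mot}.

\begin{theorem}[Presentations for the invariants $G_k$]\label{thm:symp}
Let $(X,\omega)$ be a closed connected integral symplectic 4-manifold. Let $k\gg0$, $n=n_k$ and $\Pi_k=\pi_1(T_k)$. Then
\[G_k\cong\BT_n(\Pi_k,z),\]
so $G_k$ has the presentation \eqref{R1}--\eqref{R3}. Its reduced subgroup $G_k^0$ is a central extension of
\[\{(g_1,\dots,g_n)\in\Pi_k^n\mid g_1\cdots g_n\in[\Pi_k,\Pi_k]\},\]
and $\Ab G_k^0\cong H_1(T_k;\ZZ)\otimes\RR_n$.
\end{theorem}

\begin{proof}
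The surface $H$ is dual to $L_k$. By Lemmas~\ref{lem:lef} and~\ref{lem:torus}, the triple of $f_k$ is $(\Pi_k,\Pi_k,z)$. Now apply Theorem~\ref{thm:pre} and Propositions~\ref{prop:alt} and~\ref{prop:ab}.
\end{proof}

\begin{theorem}[The simply connected case]\label{thm:sc}
If moreover $X$ is simply connected, then for $k\gg0$
\[\Ab G_k^0\cong(\ZZ^2/\Lambda_k)\otimes\RR_n,\qquad[G_k^0,G_k^0]\cong\Gamma_1\times\Gamma_2.\]
Here $\Gamma_1=\ZZ_2$ if $X$ is spin, $\Gamma_2=\ZZ_2$ if $L_k\equiv K_X\pmod2$, and each of these groups is trivial otherwise. In particular, \cite[Conjecture~1.6]{ADKY} holds and $\phi_k$ is an isomorphism.
\end{theorem}

\begin{proof}
Since $\pi_2(X)=H_2(X;\ZZ)$, we have $\Pi_k=\ZZ^2/\Lambda_k$ with $\delta=(1,0)$ and $z=(0,1)$. This gives the first formula. The map $\phi_k$ is then a surjection between isomorphic finitely generated abelian groups, so it is an isomorphism.

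A homomorphism $\chi\colon\Pi_k\to\ZZ_2$ with $\chi(z)=1$ and $\chi(\delta)=c$ exists if and only if $cL_k+K_X+3L_k$ is even. For $c=1$ this means that $X$ is spin. For $c=0$ it means that $L_k\equiv K_X\pmod2$. So the second formula follows from Proposition~\ref{prop:comm}.
\end{proof}

Theorem~\ref{thm:sc} agrees with the groups listed in \cite[Theorems~4.1, 4.2 and 4.5]{ADKY}. For instance, for $\CP^2$ the commutator subgroup is $\ZZ_2$ for odd $k$ and trivial for even $k$.

\begin{corollary}[Homotopy invariance]\label{cor:inv}
Let $h\colon X\to X'$ be an orientation-preserving homotopy equivalence between closed connected integral symplectic 4-manifolds, with $h^*c_1(L')=c_1(L)$ and $h^*K_{X'}=K_X$. Then $G_k(X)\cong G_k(X')$ and $G_k^0(X)\cong G_k^0(X')$ for $k\gg0$. Moreover, for $k\gg0$, the group $G_k(X)$ is virtually solvable if and only if $\pi_1(X)$ is.
\end{corollary}

\begin{proof}
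We have $n_k=n_k'$ and $T_k\cong h^*T_k'$, so Theorem~\ref{thm:symp} gives the first claim. The second follows from Corollary~\ref{cor:solv}, because $\pi_1(X-R)$ is a central extension of $\pi_1(X)$.
\end{proof}

We can also recover the form in which the known examples were found. Recall that $\tB_n$ is the quotient of the braid group $B_n$ by the commutator of the half twists along two arcs which cross once. Let $\tB_n^{(2)}\subset\tB_n\times\tB_n$ consist of the pairs with the same permutation and the same degree.

\begin{corollary}
If $X$ is simply connected and $k\gg0$, then $G_k$ has property $(*)$ of \cite[Definition~3.6]{ADKY}. That is, it is a quotient of $\tB_n^{(2)}$, and each geometric generator is the image of a pair of half twists with the same transposition as that generator.
\end{corollary}

\begin{proof}
The half twists in $\tB_n$ form an $n$-sheeted system. Here (S2) holds because every defining relation of $\tB_n$ says that a standard generator $\sigma_i$ is a given conjugate of some $\sigma_j$, and (S4) is \cite[Lemma~3.3]{ADKY}. The stabilizer of the first strand is generated by $\sigma_1^2,\sigma_2,\dots,\sigma_{n-1}$. So $\Pi$ is generated by $z$. The total linking number of the first strand with the others shows that $z$ has infinite order. By Proposition~\ref{prop:sys}, $\tB_n\cong\BT_n(\ZZ,1)$.

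The two projections $\ZZ^2\to\ZZ$ now give a homomorphism $\BT_n(\ZZ^2,(1,1))\to\tB_n^{(2)}$. Both groups have the same image in $S_n\times\ZZ$. On the reduced subgroups, the homomorphism induces isomorphisms of the abelianizations and of the commutator subgroups, by Propositions~\ref{prop:ab} and~\ref{prop:comm}. So it is an isomorphism. Finally, the surjection $\ZZ^2\to\Pi_k$ with $(1,1)\mapsto z$ and $(1,0)\mapsto\delta$ induces a surjection onto $G_k$.
\end{proof}

\begin{remark}
No high degree is needed when $X\subset\CP^N$ is a smooth projective surface of degree $n\ge5$. A general projection is a generic covering \cite{CF}. Its ramification curve is ample, since the Gauss map is finite \cite{Z}. The Morse argument of Lemma~\ref{lem:lef} applies to a positively curved metric on $\mathcal O(R)$, so Theorems~\ref{thm:symp} and~\ref{thm:sc} hold for $k=1$.

This includes the scrolls $(\CP^1\times\CP^1,\mathcal O(1,m))$ with $m\geq3$, which are listed as exceptions in \cite[\S4]{ADKY} on the ground that $\tG=B_{2m}$. But $\tG$ contains the central element $\delta^{-1}$ of degree $4m-2$, and $B_{2m}$ has no central element of that degree.
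\end{remark}

\begin{remark}
We make no claim about the kernel $C$ of the stabilization, which is the subject of \cite[Conjecture~1.3]{ADKY}. The projective stabilized group is $G_k/\langle\delta\rangle$ and has the same reduced subgroup $G_k^0$. The central element $\delta$ has degree $-d$ and image $(\delta,\dots,\delta)\in\Pi_k^n$. This determines it up to an element of $G_k^0\cap\ker\psi$, a group of order at most four when $X$ is simply connected. We do not resolve this last ambiguity, so Corollary~\ref{cor:inv} is stated only for $G_k$ and $G_k^0$.
\end{remark}

%=========================================================
\appendix
\section{Calculations for Propositions~\ref{prop:ab} and~\ref{prop:comm}}\label{app}
%=========================================================
Let $G=\BT_n(\Pi,z)$, with reduced subgroup $G^0$. Set
\[v_{ij}(g,h)=x_{ij}(g)x_{ij}(h)^{-1},\qquad u_{ij}(g)=v_{ij}(g,1).\]
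Then $\psi(u_{ij}(g))\in\Pi^n$ has entry $g$ at $i$, entry $g^{-1}$ at $j$, and trivial entries elsewhere. By \eqref{eq:conj}, if $\psi(t)=(t_1,\dots,t_n)\in\Pi^n$, then
\begin{equation}\label{eq:shift}
t\,x_{ij}(g)\,t^{-1}=x_{ij}(t_i\,g\,t_j^{-1}).
\end{equation}

\begin{lemma}\label{lem:gen}
The elements $u_{ij}(g)$ generate $G^0$.
\end{lemma}

\begin{proof}
They generate the same subgroup $N\subset G^0$ as the $v_{ij}(g,h)$, and $N$ is normal by \eqref{eq:conj}. The quotient $G/N$ is generated by elements $y_{ij}=y_{ji}$, which commute when disjoint and satisfy $y_{ij}y_{jl}y_{ij}^{-1}=y_{il}$. The squares $y_{ij}^2$ are therefore central. Being conjugate, they all equal one element $\tau$. Modulo $\tau$, the elements $y_{i,i+1}$ generate and satisfy the Coxeter relations of $S_n$. So the kernel of $G/N\to S_n$ is $\langle\tau\rangle$. Since $\varepsilon(\tau)=2$, we get $N=G^0$.
\end{proof}

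\begin{proof}[Proof of Proposition~\ref{prop:ab}]
The description of $\psi(G^0)$ follows from Lemma~\ref{lem:gen} and the formula $\psi([u_{12}(g),u_{13}(h)])=([g,h],1,\dots,1)$.

Let $\bar u_{ij}(g)$ be the class of $u_{ij}(g)$ in $\Ab G^0$, written additively. By \eqref{eq:shift}, conjugation by $u_{jl}(h)$ with $l\neq i,j$ sends $v_{ij}(g,h)$ to $u_{ij}(gh^{-1})$. So the class of $v_{ij}(g,h)$ is $\bar u_{ij}(gh^{-1})$. From $u_{ij}(gh)=v_{ij}(gh,h)u_{ij}(h)$ we see that $\bar u_{ij}$ is a homomorphism. By \eqref{R1}, $\bar u_{ji}=-\bar u_{ij}$.

Computing the commutator $[x_{ij}(1),u_{jl}(g)]$ by \eqref{R3} and by \eqref{eq:shift} gives
\[u_{il}(g)\,u_{jl}(g)^{-1}=v_{ij}(1,g^{-1}).\]
Hence $\bar u_{il}=\bar u_{ij}+\bar u_{jl}$. It follows that $\bar u_{12},\dots,\bar u_{1n}$ define a surjection $(\Ab\Pi)^{n-1}\to\Ab G^0$. Its composition with the map $\Ab G^0\to\Ab\Pi\otimes\RR_n$ induced by $\psi$ is an isomorphism. So both maps are isomorphisms.
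\end{proof}

From now on $\Pi$ is abelian and is written additively, and $\mathbf e_1,\dots,\mathbf e_n$ is the standard basis of $\ZZ^n$. By Proposition~\ref{prop:ab}, the group $A=[G^0,G^0]$ equals $G^0\cap\ker\psi$, so it is central in $G$. We write $A$ additively too. The commutator is therefore a biadditive pairing on $\psi(G^0)=\Pi\otimes\RR_n$ with values in $A$. It is invariant under conjugation by $G$, that is, under $S_n$. Thus
\[\beta(g,h)=[u_{ij}(g),u_{il}(h)]\]
is biadditive and does not depend on the distinct indices $i,j,l$.

\begin{lemma}\label{lem:beta}
The values of $\beta$ generate $A$, and
\[\beta(g,h)=-\beta(h,g),\qquad\beta(g,g)=\beta(g,z).\]
\end{lemma}

\begin{proof}
The $u_{1j}(g)$ generate $\Ab G^0$, so their commutators generate $A$. Writing $\mathbf e_1-\mathbf e_j=(\mathbf e_1-\mathbf e_l)+(\mathbf e_l-\mathbf e_j)$, we get $[u_{1j}(g),u_{1j}(h)]=2\beta(g,h)$. This proves the first claim. Exchanging $j$ and $l$ in the definition of $\beta$ proves the second.

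For the last claim, abbreviate $x=x_{12}$ and $u=u_{12}$, and put $t=u_{13}(g)$. By \eqref{eq:shift}, $t\,x(h)\,t^{-1}=x(g+h)$. We compute $x(g)^2x(0)^{-2}$ in two ways.

First, write $x(0)^2=y\,x_{24}(0)^2$. Then $y\in G^0$ and $\psi(y)=z\otimes(\mathbf e_1-\mathbf e_4)$. Since $t$ commutes with $x_{24}(0)$,
\[x(g)^2x(0)^{-2}=[t,x(0)^2]=[t,y]=\beta(g,z).\]
Second, \eqref{R4} gives $x(0)u(g)x(0)^{-1}=u(-g)$, and we also have $t\,u(-g)^{-1}t^{-1}=u(g)$. Hence
\[x(g)^2x(0)^{-2}=u(g)u(-g)=[t,u(-g)^{-1}]=\beta(g,g).\qedhere\]
\end{proof}

The lower bound for $A$ comes from a form of the classical spinor representation of the braid group.

\begin{lemma}\label{lem:spin}
For each homomorphism $\chi\colon\Pi\to\ZZ_2$ with $\chi(z)=1$, there is a homomorphism $A\to\ZZ_2$ sending $\beta(g,h)$ to $\chi(g)\chi(h)$.
\end{lemma}

\begin{proof}
Take the real Clifford algebra on anticommuting generators $c_1,\dots,c_n$ with $c_i^2=1$. Send
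\[x_{ij}(g)\longmapsto\frac{1+(-1)^{\chi(g)}c_ic_j}{\sqrt2}.\]
Relation \eqref{R1} holds because $\chi(z)=1$, and \eqref{R2} is clear. Conjugation by the image of $x_{ij}(g)$ sends $c_j$ to $(-1)^{\chi(g)}c_i$ and fixes $c_l$ for $l\neq i,j$, which gives \eqref{R3}. So we obtain a homomorphism from $G$ to the group of units. It sends $u_{ij}(g)$ to $(-c_ic_j)^{\chi(g)}$. As $c_1c_2$ and $c_1c_3$ anticommute, it sends $\beta(g,h)$ to $(-1)^{\chi(g)\chi(h)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comm}]
Put $\kappa(g)=\beta(g,g)$. By Lemma~\ref{lem:beta}, $\kappa$ is a homomorphism with $2\kappa=0$. Let $\Pi$ be generated by $z$ and $\delta$. Then $A$ is generated by $\beta(z,z)=\kappa(z)$ and $\beta(\delta,\delta)=\beta(\delta,z)=-\beta(z,\delta)=\kappa(\delta)$. So $\kappa$ induces a natural surjection $\Pi/2\Pi\to A$, and $2A=0$.

If $z\in2\Pi$, then $r=0$. In this case $\kappa(g)=\beta(g,z)\in2A=0$, so $A=0$.

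If $z\notin2\Pi$, then $\Pi/2\Pi$ has dimension one or two, and $r$ equals this dimension. The homomorphisms $\chi$ with $\chi(z)=1$ separate the points of $\Pi/2\Pi$. By Lemma~\ref{lem:spin}, each of them factors through $\kappa$. Hence $\kappa\colon\Pi/2\Pi\to A$ is an isomorphism.
\end{proof}

\end{document}
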